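\documentclass[10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Con}[equation]{Conjecture}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Rmk}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\As}{\operatorname{As}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\rec}{\operatorname{rec}}
\newcommand{\Nm}{\mathrm{N}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Z}{\mathbb{Z}}
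\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\LS}{\mathsf{S}}
\newcommand{\LE}{\mathsf{E}}
\newcommand{\LT}{\mathsf{T}}
\newcommand{\LP}{\mathsf{P}}

\title[Symmetric square twisted by a modular form]{The symmetric square
$L$-function of $\GL(r)$ twisted by a modular form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Takeda located the possible poles of the partial symmetric square
$L$-function of $\GL(r)$ twisted by a Hecke character. We replace the
character by a cusp form $\tau$ on $\GL(2)$. Let $\pi$ be a Maass cusp
form on $\GL(r)$ over a totally real field. Let $\tau$ come from a
holomorphic newform of level one or, more generally, from one which is
a principal series at every prime. For every $r\geq2$ we prove that the
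complete $L$-function $L(s,\pi,Sym^2\otimes\tau)$, of degree $r(r+1)$,
is holomorphic for $\Re(s)>1-\frac{1}{12r^2}$. We also prove that it
becomes entire when multiplied by any even quadratic twist of
$L(s,\pi,\wedge^2\otimes\tau)$.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section*{\bf Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $F$ be a number field with adele ring $\A$, and let $\pi$ and
$\tau$ be unitary cuspidal representations of $\GL_r(\A)$ and
$\GL_m(\A)$. With $\rec$ denoting the local Langlands correspondence,
put
\[
L(s,\pi,Sym^2\otimes\tau)=\prod_v
L\big(s,Sym^2\rec(\pi_v)\otimes\rec(\tau_v)\big),
\]
the product being over all places, and define
$L(s,\pi,\wedge^2\otimes\tau)$ in the same way. These products converge
for $\Re(s)>2$. To lift $Sym^2\pi$ by the converse theorem one needs
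their analytic continuation for a whole range of $m$.

The case $m=1$, where $\tau$ is a character $\chi$, has a long
history. It was treated for $r=2$ by Shimura and by Gelbart and Jacquet
(\cite{GJ}), for $\chi=1$ by Bump and Ginzburg (\cite{BG}), and for
$r=3$ by Banks (\cite{Banks}). For all $r$ and $\chi$, Takeda
(\cite{T1}) showed that the partial $L$-function, multiplied by an
archimedean compensation factor, is holomorphic away from $s=0,1$. He
deduced holomorphy for $\Re(s)>1-\frac1{2r}$, $s\neq1$, and later
removed the compensation factor (\cite{T2}). See also Kaplan and Yamana
(\cite{KY}), and Grbac (\cite{Grbac}) for an approach to the complete
untwisted $L$-function through Arthur's classification.

This paper is about $m=2$. If $\tau$ is dihedral, quadratic base change
brings us back to $m=1$. If $r=2$ one can use \cite{GJ}, and if $r=3$
the Langlands--Shahidi method for $F_4$ gives meromorphic continuation
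(\cite{Sh}). For $r\geq4$ that method does not apply, and we know of no
integral representation.

We work over a totally real field $F$. By a \emph{Maass
representation} we mean a unitary cuspidal representation which is
spherical at every real place; its ramification at the finite places is
arbitrary. We assume that $\tau$ satisfies the following condition.

\medskip
\noindent{\bf (H)} {\it $\tau$ is a twist, by a unitary Hecke character
of $F$, of the base change to $F$ of a holomorphic newform $f$ over
$\Q$ of weight $\kappa\geq2$ whose component at every prime is a
principal series.}
\medskip

For example, $f$ can be any cuspidal eigenform of level one, or any
newform of weight at least $2$ with primitive nebentypus. Call a Hecke
character \emph{even} if it has finite order and is trivial at all real
places. Our main result is

\medskip
\noindent{\bf Theorem \ref{T:main}.} {\it Let $\pi$ be a Maass
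representation of $\GL_r(\A)$, $r\geq 2$, and let $\tau$ satisfy
{\rm(H)}.
\begin{enumerate}
\item For every even $\eta$ with $\eta^2=1$, the product
\[
L(s,\pi,Sym^2\otimes\tau)\,L(s,\pi,\wedge^2\otimes\tau\eta)
\]
is entire, is bounded in vertical strips, and has a functional equation
relating $s$ and $1-s$.
\item The function $L(s,\pi,Sym^2\otimes\tau)$ continues
holomorphically to $\Re(s)>1-\frac{1}{12r^2}$, and has no zero with
$\Re(s)>1$.
\end{enumerate}}
\medskip

The two parts are the analogues for $\GL(2)$ twists of the main theorem
of \cite{T1} and of its corollary. The first part comes from a result
on Asai $L$-functions.

\medskip
\noindent{\bf Theorem \ref{T:Asai}.} {\it Let $L$ be a totally real
quadratic \'etale algebra over $F$, let $\Pi$ be a Maass representation
of $\GL_r(\A_L)$, and let $\tau$ satisfy {\rm(H)}. Then
$L(s,\Pi,\As\otimes\tau)$ is entire, is bounded in vertical strips, and
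has a functional equation.}
\medskip

Part (2) does not follow from part (1) by division. Our compensation
factor is a global $L$-function, and even its entire continuation would
not locate its zeros. For general $r$ its Euler product is not known to
converge absolutely for $\Re(s)>1$. Instead we apply Theorem
\ref{T:Asai} at every layer of the cyclotomic $\Z_2$-extension of
$F$. This expresses the logarithm of a suitable compensation factor as
a telescoping series of logarithms of entire functions. A zero density
estimate and the three circles theorem make the series converge inside
the critical strip. No unproved bound towards the Ramanujan conjecture
is used.

One expects more, namely

\medskip
\noindent{\bf Conjecture \ref{Con:main}.} {\it For $\pi$ and $\tau$ as
above, $L(s,\pi,Sym^2\otimes\tau)$ is entire.}
\medskip

We do not prove this, and we do not remove the local conditions on
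$\pi$ and $f$.

The proof of Theorem \ref{T:Asai} treats $\tau$ as if it were induced
from a character of a CM extension. This is true at each place,
although the local data do not come from a global field. We attach to
the local data a theta series on pencils of positive definite Hermitian
forms, and unfold it column by column to the geometric side of the
Kuznetsov formula. Each step would ordinarily be a Poisson
summation. Here it is the Voronoi formula for $\tau$ over the algebra
generated by the eigenvalues of a pencil. That algebra is totally real
by positivity, so the formula is supplied by Dieulefait's base change
theorem (\cite{Di}).

Several ideas are borrowed. Substituting the Satake parameters of a
cusp form for those of an Eisenstein series is the idea of Ikeda's lift
(\cite{Ik}). Combining a trace formula with a Rankin--Selberg integral
goes back to Jacquet and Zagier (\cite{JZ}). The orbits we use are
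those of Jacquet and Rallis. Partial Fourier transforms and the Weil
representation were applied to them by W.~Zhang (\cite{Z1,Z2}) and
Beuzart-Plessis (\cite{BP2}). The comparison of Hermitian and ordinary
Kloosterman integrals originates with Jacquet and Ye (\cite{JY}). The
zero density estimate uses the Hal\'asz--Montgomery method (\cite{Mo})
with a Rankin--Selberg majorant, as in \cite{BTZ}.

\medskip
\begin{center}{\bf Notations}\end{center}

From now on $F$ is totally real and $\tau$ satisfies (H). We fix a
nontrivial character $\psi$ of $F\backslash\A$ and use self-dual
measures for Fourier transforms. For a totally real \'etale algebra
$K$, the set of totally positive elements is $K^+$. For
$c\in F^\times$ we put $\varepsilon(c)=\sgn\Nm_{F/\Q}(c)$.

The upper triangular unipotent subgroup of $\GL_k$ is $N_k$. We put
$e_k=(0,\dots,0,1)$ and
$u(x)=\left(\begin{smallmatrix}I_{k-1}&x\\&1\end{smallmatrix}\right)$.
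The usual adelic height is $\|\cdot\|$, the contragredient of $\sigma$
is $\tilde\sigma$, and $\Sch$ denotes a Schwartz space. The sign
$\doteq$ means equality up to a nonzero constant which depends neither
on the test functions nor on the variables.

We call a complete $L$-function $L(s)$ \emph{nice} if it is entire, is
bounded in vertical strips, and satisfies
\[
L(s)=c\,\mathbf q^{1/2-s}\,\overline{L(1-\bar s)}
\]
for a constant $c$. Here $\mathbf q$ is the absolute conductor given by
the local $\epsilon$-factors of Artin type. Evaluation on the critical
line shows that $|c|=1$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf The Voronoi formula over totally real algebras}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{Thm}[{\cite[Theorem 1.2]{Di}}]
Let $f$ be a newform of any level and of weight at least $2$, and let
$K$ be any totally real number field. There is a Hilbert newform over
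$K$ whose $\ell$-adic Galois representations are the restrictions of
those of $f$.
\end{Thm}

By local-global compatibility (\cite{Ca,Ta}) we get, for every totally
real $K\supseteq F$, a cuspidal representation $\tau_K$ whose local
parameters are the restrictions of those of $\tau$. Condition (H) is
preserved by this base change, by unitary twists and by
$\tau\mapsto\tilde\tau$. All local components of $\tau$ are tempered,
by Deligne's theorem and \cite{Ca}.

Put $E_v=F_v\times F_v$ for finite $v$ and $E_v=\C$ for real $v$. Let
$\E$ be the restricted product of the $E_v$. It is a quadratic
$\A$-algebra with an involution $z\mapsto\bar z$. Put
$|z|=|z\bar z|_\A$ and $\psi_\E(z)=\psi(z+\bar z)$. By (H) there is a
unitary character $\mu=\otimes\mu_v$ of $\E^\times$ such that
\[
\rec(\tau_v)=\Ind_{E_v}^{F_v}\mu_v\quad\text{for all }v.
\]
At a finite place this means the direct sum of the two components of
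$\mu_v$. Let $\omega$ be the central character of $\tau$. The
restriction of $\mu_v$ to $F_v^\times$ is $\omega_v$ for finite $v$ and
$\omega_v\sgn$ for real $v$. Hence
\begin{equation}\label{E:mu}
\mu(c)=\varepsilon(c)\qquad(c\in F^\times).
\end{equation}
The character $\mu^{-1}$ plays the same role for $\tilde\tau$.

Let $K$ be a totally real \'etale $F$-algebra of degree $k$. Put
$\E_K=\E\otimes_FK$, $\mu_K=\mu\circ\Nm_{K/F}$ and
$\T=\{z\in\E_K:z\bar z=1\}$. For $\xi\in K^+$ the set
$\{z:z\bar z=\xi\}$ is a coset of $\T$, and we give it the measure
coming from a fixed Haar measure on $\T$. For $\varphi\in\Sch(\E_K)$
put
\[
\hat\varphi(z')=\int\varphi(z)\psi_\E(\tr_{K/F}zz')\,dz.
\]

\begin{Prop}\label{P:Voronoi}
There is a root of unity $\lambda$, independent of $K$ and $\varphi$,
such that
\[
\sum_{\xi\in K^+}\int_{z\bar z=\xi}\varphi(z)\mu_K(z)\,dz
=\lambda^k\sum_{\xi\in K^+}\int_{z\bar z=\xi}\hat\varphi(z)\mu_K(z)^{-1}\,dz.
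\]
Both sides converge absolutely.
\end{Prop}
\begin{proof}
The integral of $|\varphi|$ over $z\bar z=\xi$ vanishes for $\xi$
outside a lattice. On the lattice it is at most a divisor function
times a rapidly decreasing function. This gives convergence and
continuity in $\varphi$. So we may assume that $K$ is a field and that
$\varphi=\otimes\varphi_w$, with Hermite functions at the real places.

For each place $w$ of $K$ put
\[
W_w(\xi)=|\xi|_w^{1/2}\int_{z\bar z=\xi}\varphi_w(z)\mu_{K,w}(z)\,dz,
\]
which is zero if $w$ is real and $\xi<0$. We use the Weil
representation models of the principal and discrete series
(\cite[\S\S1, 3, 5]{JL}). They show that $W_w$ lies in the Kirillov
model of $\tau_{K,w}$ and is the normalized spherical vector for almost
all $w$. They also show that
$\left(\begin{smallmatrix}&1\\-1&\end{smallmatrix}\right)$ sends $W_w$
to
\[
\xi\longmapsto\lambda_w\,\omega_{\tau_K,w}(\xi)\,|\xi|_w^{1/2}
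\int_{z\bar z=\xi}\hat\varphi_w(z)\mu_{K,w}(z)^{-1}\,dz.
\]
(After Mellin transformation this is Tate's local functional equation.)
Here $\lambda_w=1$ for finite $w$, and for $w$ above a real place $v$
it is the Weil constant $\lambda(\C/\R,\psi_v)$.

The cusp form in $\tau_K$ attached to $\otimes W_w$ takes the same
value at the identity and at the rational Weyl element. Writing out its
two Fourier expansions gives the formula, with
$\lambda=\prod_{v|\infty}\lambda(\C/\R,\psi_v)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf Theta series on pencils of Hermitian forms}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $L=F\oplus F\iota$ with $\iota^2=D\in F^+$. We allow $D$ to be a
square. The involution of $\E$ extends $L$-linearly to $\E_L$. Put
\[
G_k=\GL_k(\E_L),\qquad H_k=\GL_k(\E),\qquad h^*={}^t\bar h.
\]
Let $\X_k$ be the set of $g\in G_k$ with $g^*=g$ which are positive
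definite at all real places of $L$. The group $G_k$ acts on it by
$g\cdot h=h^*gh$. Let $X_k\subset\X_k$ be the set of totally positive
definite symmetric matrices in $\GL_k(L)$. For $h\in H_k$ write
\[
\mu_s(h)=\mu(\det h)|\det h|^s.
\]

Write $g\in X_k$ as $g=A+\iota B$, with $A$ and $B$ symmetric over
$F$. Then $A$ is totally positive definite, being the average of $g$
and its conjugate over $F$. Hence $Y=A^{-1}B$ is semisimple with
totally real eigenvalues. For a row vector $w$ and a column vector $b$
over $F$, put
\[
\Delta(g,w)=\det(w;wY;\dots;wY^{k-1}),\qquad
\Delta'(g,b)=\det(b,Yb,\dots,Y^{k-1}b).
\]
An element $h\in\GL_k(F)$ sends $(g,w)$ to $(g\cdot h,wh)$ and $(g,b)$
to $(g\cdot h,h^{-1}b)$. It multiplies $\Delta$ by $\det h$ and
$\Delta'$ by $\det h^{-1}$.

\subsection{\bf The functional equation}

Let $\Sch_k$ be the space of Schwartz functions on $\X_k\times\E^k$
which vanish when the first variable is outside a compact set. The
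second variable is a row or a column according to context. For
$\Psi\in\Sch_k$ define
\begin{align*}
\Theta_k(\Psi,s)&=\sum_{(g,w)}\varepsilon(\Delta(g,w))
\int_{H_k}\Psi(g\cdot h,wh)\mu_s(h)\,dh,\\
\Theta'_k(\Psi,s)&=\sum_{(g,b)}\varepsilon(\Delta'(g,b))
\int_{H_k}\Psi(g\cdot h,h^{-1}b)\mu_s(h)\,dh.
\end{align*}
The sums run over the $\GL_k(F)$-orbits in $X_k\times F^k$ on which
$\Delta$, respectively $\Delta'$, is nonzero. By (\ref{E:mu}) each term
depends only on the orbit. Put
\[
\hat\Psi(g,b)=\int_{\E^k}\Psi(g,w)\psi_\E(wb)\,dw.
\]

\begin{Prop}\label{P:FE}
The two series converge absolutely for all $s$, and
\[
\Theta_k(\Psi,s)=\lambda^k\,\Theta'_k(\hat\Psi,s-1).
\]
\end{Prop}
\begin{proof}
We group the orbits by the characteristic polynomial $p$ of $Y$. The
map
\[
g=A+\iota B\longmapsto\det(A+xB)^2/\Nm_{L/F}(\det g)
\]
sends $\X_k$ continuously to the polynomials over $\A$ of degree at
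most $2k$, and it is $H_k$-invariant. On $X_k$ it has coefficients in
$F$ and determines $p$. So only finitely many $p$ contribute.

Fix such a $p$. As $Y$ is semisimple and has a cyclic vector,
$K=F[y]=F[x]/(p)$ is a totally real \'etale algebra of degree
$k$. Identify columns with elements of $K$ by the basis
$1,y,\dots,y^{k-1}$. Let $w_z$ be the row $b\mapsto\tr_{K/F}(zb)$, and
let $g_\alpha$ be the form
\[
(b,b')\longmapsto\tr_{K/F}\big(\alpha(1+\iota y)bb'\big).
\]
The orbits belonging to $p$ are represented, each exactly once, by
$(g_\alpha,w_1)$, respectively $(g_\alpha,1)$, with $\alpha\in K^+$. We
have $\Delta'(g_\alpha,1)=1$, and $\Delta(g_\alpha,w_1)$ is the
discriminant of $p$, which is totally positive. So all the signs are
$+1$. An element $z\in\E_K^\times\subset H_k$ acts by
$g_\alpha\cdot z=g_{\alpha z\bar z}$ and $w_1z=w_z$.

Let $\mathcal C$ be the set of $h\in H_k$ for which $g_1\cdot h$ lies
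in the projection to $\X_k$ of the support of $\Psi$. We claim that
$\T\backslash\mathcal C$ is compact. Write $g_1=A+\iota B$. For
$h\in\mathcal C$ the idele $\det(h^*h)$ stays in a compact set, so
$h^*Ah$ stays in a compact subset of $H_k$, and $h^{-1}yh$ stays in a
compact set of matrices. Since $y$ is rational and regular semisimple,
$h=zh_0$ with $z\in\E_K^\times$ and $h_0$ in a compact set. Then
$z\bar z$ stays in a compact subset of $\A_K^\times$, which proves the
claim.

Choose $\beta\in C_c(H_k)$, $\beta\geq0$, with
$\int_\T\beta(th)\,dt=1$ on $\mathcal C$, and put
\[
\varphi(z)=\int_{H_k}\Psi(g_1\cdot h,w_zh)\mu_s(h)\beta(h)\,dh.
\]
This is a Schwartz function on $\E_K$, and
\[
\hat\varphi(z)=\int_{H_k}\hat\Psi(g_1\cdot h,h^{-1}z)\mu_{s-1}(h)\beta(h)\,dh.
\]
Let $\xi\in K^+$ and choose $z_0$ with $z_0\bar z_0=\xi$. By the
product formula $|\det z_0|=1$. Integration over $z_0\T$ removes
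$\beta$, and we get
\begin{align*}
\int_{z\bar z=\xi}\varphi\,\mu_K
&=\int\Psi(g_1\cdot h,w_{z_0}h)\mu_s(z_0h)\,dh
=\int\Psi(g_{1/\xi}\cdot h,w_1h)\mu_s(h)\,dh,\\
\int_{z\bar z=\xi}\hat\varphi\,\mu_K^{-1}
&=\int\hat\Psi(g_1\cdot h,h^{-1}z_0)\mu_{s-1}(z_0^{-1}h)\,dh
=\int\hat\Psi(g_\xi\cdot h,h^{-1}1)\mu_{s-1}(h)\,dh.
\end{align*}
Now sum over $\xi$ and apply Proposition \ref{P:Voronoi}. The same
computation with absolute values proves the convergence.
\end{proof}

\subsection{\bf Unfolding}

Define a character $\theta$ of $N_k(\E_L)$, trivial on $N_k(\E)$, by
\[
\theta(u)=\psi_\E(b_1+\dots+b_{k-1}),\qquad
u_{i,i+1}=c_i+\iota b_i\quad(b_i,c_i\in\E).
\]
We view $t\in(L^+)^k$ as a diagonal matrix in $X_k$. Put
\begin{align*}
\Omega_\Psi(t;h,w)&=\int_{N_k(\E_L)}\Psi(t\cdot uh,w)\theta(u)^{-1}\,du,\\
\I_k(\Psi,s)&=\int_{N_k(\E)\backslash H_k}\ \sum_{t\in(L^+)^k}
\Omega_\Psi(t;h,e_kh)\,\mu_s(h)\,dh.
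\end{align*}
For $y>0$ let $[y]$ be the subset of $N_k(\E)\backslash H_k$ where
$|\det h|=y$, with the measure for which
$\int=\int_0^\infty\int_{[y]}d^\times y$.

\begin{Lem}\label{L:gauge}
Let $W_j(h,w)$ be a family of functions on $G_k\times\E^k$, indexed
measurably by a measure space. Suppose that they are smooth in $h$,
right invariant under a fixed open compact subgroup at the finite
places, and that $W_j(uh,w)=\theta(u)W_j(h,w)$. Suppose that there is
$d$ such that, for every right derivative $\D$ in $h$,
\[
\int|\D W_j(h,w)|\,dj\leq\|h\|^d\,\Phi_\D(w)
\]
with $\Phi_\D$ a Schwartz function. Then for all large $\sigma$ and all
$y>0$,
\[
\int_{[y]}\int|W_j(h,e_kh)|\,dj\,dh\ll_\sigma y^{-\sigma}.
\]
\end{Lem}
\begin{proof}
Write $h=am$ with $a$ diagonal and $m$ in the standard maximal compact
subgroup. Put $y_i=a_i/a_{i+1}$ for $i<k$ and $y_k=a_k$. Right
translation of $a$ by the element of the $i$-th simple root subgroup
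with entry $\iota x$ multiplies $W_j$ by $\psi_\E(y_ix)$. Hence, for
$i<k$, the finite part of $y_i$ lies in a fixed compact set $U$ on the
support. Differentiating in $x$, we see that any power of an
archimedean component of $y_i$ can be absorbed in $\D$. For $i=k$ the
same conclusions come from $\Phi_\D$.

So for some $d'$ and every $n$ the integrand, including the modular
character, is
\[
\ll_n\prod_{i=1}^k\Big(|y_i|^{-d'}\,1_U(y_{i,\rm fin})
\prod_{v|\infty}(1+|y_{i,v}|)^{-n}\Big).
\]
Multiply this by $|\det h|^\sigma=\prod|y_i|^{i\sigma}$, with
$\sigma>d'+1$ and $n$ large. The result is a product of convergent Tate
integrands whose archimedean factors are bounded. Its integrals over
the sets $[y]$ are therefore bounded.
\end{proof}

\begin{Lem}\label{L:convergence}
The integral $\I_k(\Psi,s)$ converges absolutely for all $s$, and its
integrand vanishes unless $|\det h|$ lies in a compact subset of
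$\R_{>0}$.
\end{Lem}
\begin{proof}
The second claim follows from the product formula for $\det t$. Suppose
that $t\cdot uh$ lies in a fixed compact set. Then all the minors of
$t\cdot u$ lie in an adelic box of size $\ll\|h\|^{O(1)}$. The leading
principal minors are the elements $t_1\cdots t_i$ of $L^\times$. So
there are $\ll\|h\|^{O(1)}$ choices of $t$, and by the product formula
each has height $\ll\|h\|^{O(1)}$. The entries of $u$ are minors
divided by leading principal minors, so $u$ lies in a set of volume
$\ll\|h\|^{O(1)}$. The exponents depend only on $k$ and $F$. Thus Lemma
\ref{L:gauge} applies to the family $\Omega_\Psi(t;\cdot,\cdot)$.
\end{proof}

\begin{Lem}\label{L:determinant}
Let $g'\in X_{k-1}$, $t\in L^+$, $b\in F^{k-1}$ and
$g=\diag(g',t)\cdot u(\iota b)$. Then
$\Delta(g,e_k)=(-1)^{k-1}c\,\Delta'(g',b)$ for some $c\in F^+$.
\end{Lem}
\begin{proof}
Write $g'=A'+\iota B'$ and $Y'=A'^{-1}B'$. Above the diagonal, the last
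columns of $A$ and $B$ are $DB'b$ and $A'b$. We act by $u(-DY'b)$,
which does not change $\Delta(g,e_k)$. Then $A$ becomes $\diag(A',a)$
with $a\in F^+$, and
\[
Y=\begin{pmatrix}Y'&b_1\\ a^{-1}\,{}^tb_1A'&\ast\end{pmatrix},
\qquad b_1=(1-DY'^2)b.
\]
For $j\geq1$ the row $e_kY^j$ is congruent to
$(a^{-1}\,{}^tb_1A'Y'^{j-1},0)$ modulo the preceding rows. Since
$A'Y'={}^tY'A'$, we obtain
\[
\Delta(g,e_k)=(-1)^{k-1}a^{1-k}\det(A')\det(1-DY'^2)\,\Delta'(g',b).
\]
Finally $\det(1-DY'^2)=\Nm_{L/F}(\det g')/\det(A')^2$ is totally
positive.
\end{proof}

\begin{Prop}\label{P:unfolding}
We have $\Theta_k(\Psi,s)\doteq\I_k(\Psi,s)$.
\end{Prop}
\begin{proof}
For $k=1$ this is the definition. Let $k\geq2$. Every orbit in
$\Theta_k$ contains a pair $(g,e_k)$. By positivity, $g$ is uniquely of
the form $\diag(g',t)\cdot u(c+\iota b)$ with $g'\in X_{k-1}$,
$t\in L^+$ and $b,c\in F^{k-1}$. Using the stabilizer of $e_k$ we make
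$c=0$. By Lemma \ref{L:determinant}, the orbits in $\Theta_k$ thus
correspond bijectively to the pairs consisting of $t\in L^+$ and an
orbit $(g',b)$ in $\Theta'_{k-1}$. The signs agree up to a constant.

Write $h=h'u(c)m$ with $h'\in H_{k-1}$, $c\in\E^{k-1}$, and $m$ running
over the product of the center and the maximal compact subgroup of
$H_k$. Then $dh=dh'\,dc\,dm$. Since $u(x)h'=h'u(h'^{-1}x)$, we get
\[
\Theta_k(\Psi,s)\doteq\int\sum_{t\in L^+}
\Theta'_{k-1}(\Psi'_{t,m},s)\,\mu_s(m)\,dm,
\]
where
\[
\Psi'_{t,m}(g',b)=\int_{\E^{k-1}}
\Psi\big(\diag(g',t)\cdot u(c+\iota b)m,\ e_km\big)\,dc.
\]
For fixed $t$ the map $(g',x)\mapsto\diag(g',t)\cdot u(x)$ is
proper. Hence $\Psi'_{t,m}$ is smooth and compactly supported.

Define $\Psi_{t,m}\in\Sch_{k-1}$ by $\hat\Psi_{t,m}=\Psi'_{t,m}$. By
Proposition \ref{P:FE} and induction,
\[
\Theta'_{k-1}(\Psi'_{t,m},s)\doteq\Theta_{k-1}(\Psi_{t,m},s+1)
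\doteq\I_{k-1}(\Psi_{t,m},s+1).
\]
Fourier inversion and the substitution $x=h'(c+\iota b)$ give
\begin{multline*}
\Psi_{t,m}(g'\cdot h',e_{k-1}h')\\
=|\det h'|^{-2}\int_{\E_L^{k-1}}
\Psi\big(\diag(g',t)\cdot u(x)h'm,\ e_km\big)\theta(u(x))^{-1}\,dx.
\end{multline*}
Therefore $\Theta_k(\Psi,s)$ is a constant multiple of
\[
\int\sum_{t}\int_{N_{k-1}(\E)\backslash H_{k-1}}\sum_{t'}
\Omega_\Psi\big((t',t);h'm,e_km\big)\,\mu_s(h'm)\,
\frac{dh'}{|\det h'|}\,dm.
\]
Now $|\det h'|^{-1}dh'\,dm$ is the invariant measure on
$N_k(\E)\backslash H_k$. By Lemma \ref{L:convergence} and Fubini's
theorem the last expression is $\I_k(\Psi,s)$.
\end{proof}

Take $k=r$. For $\phi\in C_c^\infty(\X_r)$ and $\Phi\in\Sch(\E^r)$ put
\begin{align*}
\mathcal K_\phi(h)&=\sum_{t\in(L^+)^r}\int_{N_r(\E_L)}
\phi(t\cdot uh)\theta(u)^{-1}\,du,\\
J(y;\phi,\Phi,\mu)&=\int_{[y]}\mathcal K_\phi(h)\Phi(e_rh)\mu(\det h)\,dh.
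\end{align*}
Let $\check\phi(g)=\phi({}^tg^{-1})$, and let $\hat\Phi$ be the Fourier
transform of $\Phi$.

\begin{Cor}\label{C:summation}
There is a constant $c_0\neq0$ such that, for all $\phi$, $\Phi$ and
$y$,
\[
J(y;\phi,\Phi,\mu)=c_0\,y^{-1}J(y^{-1};\check\phi,\hat\Phi,\mu^{-1}).
\]
\end{Cor}
\begin{proof}
We have $g^{-1}=(1-\iota Y)(1-DY^2)^{-1}A^{-1}$. So $g\mapsto g^{-1}$
replaces $Y$ by $-{}^tY$, and
$\Delta(g^{-1},{}^tb)=(-1)^{r(r-1)/2}\Delta'(g,b)$. The substitution
$h\mapsto{}^th^{-1}$ therefore turns
$\Theta'_r(\phi\otimes\hat\Phi,s-1)$ into
$\pm\Theta_r(\check\phi\otimes\hat\Phi,1-s)$, formed with $\mu^{-1}$.
Apply Proposition \ref{P:FE} to $\tau$, and Proposition
\ref{P:unfolding} to $\tau$ and $\tilde\tau$. They show that the two
sides of the asserted identity have the same Mellin transform. Both
sides are continuous and compactly supported in $y$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
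\section{\bf The Asai $L$-function twisted by $\tau$}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

For a representation $\Pi$ of $\GL_r(\A_L)$, let $\As(\Pi_v)$ be the
tensor induction of $\rec(\Pi_v)$ from $L_v$ to $F_v$. If $L_v$ is
split, this is the tensor product of the two parameters. Put
\[
R_v=\As(\Pi_v)\otimes\rec(\tau_v),\qquad
L(s,\Pi,\As\otimes\tau)=\prod_vL(s,R_v).
\]
If $L=F\times F$, a Maass representation of $\GL_r(\A_L)$ means a pair
of Maass representations of $\GL_r(\A)$.

\begin{Thm}\label{T:Asai}
If $\Pi$ is a Maass representation of $\GL_r(\A_L)$, then
$L(s,\Pi,\As\otimes\tau)$ is nice.
\end{Thm}

To prove this we expand $\mathcal K_\phi$ spectrally and isolate $\Pi$
in Corollary \ref{C:summation}.

\subsection{\bf Local theory}

Let $\theta_L$ be the generic character of
$N_r(L)\backslash N_r(\A_L)$ defined by the additive character
$c+\iota b\mapsto\psi(b)$ of $\A_L$. Write $\phi^h(g)=\phi(g\cdot h)$.
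Let $w$ be a place of $L$, and let $\phi$ be a test function on the
component of $\X_r$ at $w$. We attach to it a function
$\ff_\phi\in C_c^\infty(\GL_r(L_w))$.

If $w$ is finite, that component is $\{(x,{}^tx):x\in\GL_r(L_w)\}$, and
we put $\ff_\phi(x)=\phi(x,{}^tx)$. If $w$ is real, fix
$\rho\in C_c^\infty(N_r(\R))$ with $\int\rho\,\theta_L^{-1}=1$. Put
\[
\ff_\phi({}^tu_2tu_1)=\rho(u_1)\rho(u_2)
\int_{N_r(\C)}\phi(t\cdot u)\theta(u)^{-1}\,du
\]
for $t$ positive diagonal and $u_i\in N_r(\R)$, and put $\ff_\phi=0$
elsewhere. In both cases $\phi$ and $\ff_\phi$ \emph{match}, which
means that for all diagonal $t$
\begin{equation}\label{E:match}
\iint\ff_\phi({}^tu_2tu_1)\theta_L(u_1u_2)^{-1}\,du_1\,du_2
=\int\phi(t\cdot u)\theta(u)^{-1}\,du.
\end{equation}

Let $\sigma$ be an irreducible generic unitary representation of
$\GL_r(L_w)$. We denote by $\B_\sigma$ the Bessel distribution
\[
\B_\sigma(\ff)=\sum_e\ell^-(\tilde\sigma(\ff)e)\,\overline{\ell(e)}.
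\]
Here $e$ runs over an orthonormal basis of $\tilde\sigma$, and $\ell$
and $\ell^-$ are nonzero Whittaker functionals for $N_r$ and
${}^tN_r$. Their characters are chosen so that $\B_\sigma$ transforms
like the left side of (\ref{E:match}). Put
\[
W_{\sigma,\phi}(h)=\B_\sigma(\ff_{\phi^h}).
\]

At a finite place $\tilde\sigma(\ff)$ runs over all smooth operators of
finite rank. So the functions $W_{\sigma,\phi}$ make up the whole
Whittaker model of $\sigma\otimes\sigma$. At a real place we use the
Bessel identity for $\C/\R$, in the following special case.

\begin{Prop}[Offen \cite{Of}; Feigon, Lapid and Offen {\cite[\S12]{FLO}}]
\label{P:Bessel}
Let $\sigma$ be an irreducible generic unitary spherical representation
of $\GL_r(\R)$, and let $W^\circ$ be the spherical Whittaker function
of its base change $\sigma_\C$. If $\phi$ is supported on the positive
definite Hermitian matrices and matches $\ff$, then
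\[
\B_\sigma(\ff)\doteq\int_{\GL_r(\C)}\phi(x^*x)W^\circ(x^{-1})\,dx.
\]
\end{Prop}

Let us indicate why the constant is nonzero. The representation
$\sigma$ is induced from characters $|\cdot|^{s_i}$ with
$|\Re(s_i)|<\frac12$. In the identity for principal series the period
attached to a definite form is the integral over the compact unitary
group. The constant is a product of Tate factors
$\gamma(s_i-s_j,\sgn,\psi)^{\pm1}$, up to a nonzero normalizing
factor. These have no zero or pole for $|\Re(s_i-s_j)|<1$.

Consequently, at a real place,
\begin{equation}\label{E:real}
W_{\sigma,\phi}(h)\doteq\int\phi(x^*x)W^\circ(hx^{-1})\,dx.
\end{equation}
These functions lie in the Whittaker model of $\sigma_\C$. They include
$W^\circ$ and are stable under differentiation, so they include all
vectors which are finite under the maximal compact subgroup.

Put $W^\vee(h)=W(w_r\,{}^th^{-1})$, where $w_r$ is antidiagonal with
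entries $1,-1,1,\dots$ from the top. Then
\begin{equation}\label{E:dual}
W_{\tilde\sigma,\check\phi}\doteq W_{\sigma,\phi}^\vee .
\end{equation}
At a real place this follows from (\ref{E:real}). At a finite place
both sides define nonzero equivariant maps from
$C_c^\infty(\GL_r(L_w))$ to the same irreducible representation of
$\GL_r(L_w)\times\GL_r(L_w)$, and such a map is unique up to a scalar.

Now let $v$ be a place of $F$, and let $W$ be in the Whittaker model of
the base change of $\Pi_v$ to $E_v\otimes L$. Put
\[
Z_v(s,W,\Phi,\mu_v)=\int_{N_r(E_v)\backslash\GL_r(E_v)}
W(h)\Phi(e_rh)\mu_v(\det h)|\det h|^s\,dh.
\]
For real $v$ this is a Rankin--Selberg integral for
$\GL_r(\C)\times\GL_r(\C)$. For finite $v$ and decomposable data it is
a product of two Rankin--Selberg or Asai integrals, twisted by the two
components of $\mu_v$. We need three known facts about these integrals.
\begin{itemize}
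\item[(a)] For unramified data, $Z_v=L(s,R_v)$ (\cite{JS,Fl}).
\item[(b)] Up to an exponential factor, $L(s,R_v)$ is a finite sum of
integrals $Z_v$. At real $v$ the functions $W$ can be taken finite
under the maximal compact subgroup. (See \cite{JPSS}, \cite{Ma} and
\cite[Theorem 2.7]{Ja}.)
\item[(c)] The integrals continue meromorphically, and
\[
Z_v(1-s,W^\vee,\hat\Phi,\mu_v^{-1})\doteq
|d_0|_v^{s}\,\gamma(s,R_v,\psi_v)\,Z_v(s,W,\Phi,\mu_v),
\]
where $d_0\in F^\times$ is a power of $4D$ independent of $v$
(\cite{JPSS,Ja,BP1}).
\end{itemize}

\subsection{\bf The spectral expansion}

For $\phi\in C_c^\infty(\X_r)$ define $\ff_\phi$ place by place. For
$\ff\in C_c^\infty(\GL_r(\A_L))$ the Kuznetsov formula reads
\[
\iint_{(N_r(L)\backslash N_r(\A_L))^2}\ \sum_{\gamma\in\GL_r(L)}
\ff({}^tu_2\gamma u_1)\theta_L(u_1u_2)^{-1}\,du_1\,du_2
=\int\B_\Sigma(\ff)\,d\Sigma .
\]
Here $\Sigma$ runs over the representations in the spectral
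decomposition of $L^2(\GL_r(L)\backslash\GL_r(\A_L))$, and $\B_\Sigma$
is the contribution of $\tilde\Sigma$. The formula is obtained by
integrating the spectral expansion of the automorphic kernel $K_\ff$
over a compact set.

Take $\ff=\ff_{\phi^h}$. Because of its support at the real places,
only those $\gamma$ contribute whose leading principal minors are
totally positive. These form the double cosets ${}^tN_r(L)\,t\,N_r(L)$
with $t\in(L^+)^r$. So (\ref{E:match}) gives
\begin{equation}\label{E:spectral}
\mathcal K_\phi(h)\doteq\int W_{\Sigma,\phi}(h)\,d\Sigma,\qquad
W_{\Sigma,\phi}(h):=\B_\Sigma(\ff_{\phi^h}).
\end{equation}
We have $W_{\Sigma,\phi}(uh)=\theta(u)W_{\Sigma,\phi}(h)$. For cuspidal
$\Pi$ and decomposable $\phi$, multiplicity one and the existence and
uniqueness of Whittaker models give
$W_{\Pi,\phi}\doteq\prod_wW_{\Pi_w,\phi_w}$.

\begin{Lem}\label{L:spectral_bound}
There is $d$, independent of $\phi$, such that
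$\int|W_{\Sigma,\phi}(h)|\,d\Sigma\ll_\phi\|h\|^d$.
\end{Lem}
\begin{proof}
By \cite[\S4]{Ar} there are $n$ and $d_1$ such that, for $\ff$ of fixed
support and level, the spectral expansion of the kernel satisfies
\[
\int|K_{\ff,\Sigma}(x,x')|\,d\Sigma\ll
\|\ff\|_{C^n}\|x\|^{d_1}\|x'\|^{d_1}.
\]
At the finite places $\ff_{\phi^h}$ is a two-sided translate of
$\ff_\phi$ by the components of $h$. At the real places it is supported
on elements of height $\ll\|h\|^{O(1)}$, and its derivatives of order
at most $n$ are $\ll\|h\|^{O(1)}$. Use a partition of unity to write it
as a sum of translates of functions with fixed support. The number of
terms, the heights of the translations and the $C^n$-norms are all
$\ll\|h\|^{O(1)}$, with exponents independent of $\phi$. The
translations can be moved to $x$ and $x'$, and the lemma follows.
\end{proof}

Differentiating $W_{\Sigma,\phi}$ amounts to differentiating $\phi$. So
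Lemma \ref{L:gauge} applies to the family
$W_{\Sigma,\phi}(h)\Phi(w)$. Put
\begin{align*}
z_\Sigma(y)&=\int_{[y]}W_{\Sigma,\phi}(h)\Phi(e_rh)\mu(\det h)\,dh,\\
z'_\Sigma(y)&=\int_{[y]}W_{\tilde\Sigma,\check\phi}(h)\hat\Phi(e_rh)
\mu(\det h)^{-1}\,dh.
\end{align*}
Both are integrable in $\Sigma$. Corollary \ref{C:summation} and
(\ref{E:spectral}) give
\begin{equation}\label{E:average}
\int\big(z_\Sigma(y)-c_0y^{-1}z'_\Sigma(y^{-1})\big)\,d\Sigma=0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:Asai}]
Fix $y$ and decomposable $\phi$ and $\Phi$. Let $S$ be a finite set of
places outside which all data, including $\Pi$, $\psi$ and $2D$, are
unramified. Replace the component of $\phi$ outside $S$ by an arbitrary
element of the spherical Hecke algebra. This multiplies $z_\Sigma$ and
$z'_\Sigma$ by the same Hecke eigenvalue, and (\ref{E:average}) still
holds.

The eigenvalues form a self-adjoint algebra of continuous functions on
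the compact space of Satake parameters of unitary spherical
representations outside $S$. This algebra contains the constants and
separates points. By the Stone--Weierstrass theorem, the finite measure
in (\ref{E:average}) has zero image on that space.

By the classification theorem of Jacquet and Shalika (\cite{JS}), a
cuspidal representation shares its Satake parameters with no other
$\Sigma$. So the measure vanishes on the family
$\Pi\otimes|\det|^{it}$, where $t\in\R$, or $t\in\R^2$ if $L$ is
split. On this family $d\Sigma$ is Lebesgue measure and the integrand
is continuous. Hence
\begin{equation}\label{E:individual}
z_\Pi(y)=c_0\,y^{-1}z'_\Pi(y^{-1})\qquad(y>0).
\end{equation}

Apply Lemma \ref{L:gauge} to the single function $W_{\Pi,\phi}$, which
has uniform moderate growth, and to its dual. It shows that $z_\Pi$ and
$z'_\Pi$ decrease rapidly as $y\to\infty$. By (\ref{E:individual}) they
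also decrease rapidly as $y\to0$. So their Mellin transforms are entire
and bounded in vertical strips. For large $\Re(s)$, fact (a) gives
\[
\int_0^\infty z_\Pi(y)y^s\,d^\times y\doteq L^S(s,\Pi,\As\otimes\tau)
\prod_{v\in S}Z_v(s,W_{\Pi_v,\phi_v},\Phi_v,\mu_v).
\]
The functions $W_{\Pi_v,\phi_v}$ span all the Whittaker functions
needed in (b). Thus, up to an exponential factor,
$L(s,\Pi,\As\otimes\tau)$ is a finite linear combination of such Mellin
transforms. So it is entire and bounded in vertical strips.

Finally take the Mellin transform of (\ref{E:individual}), and use
(\ref{E:dual}), fact (c) and the product formula for $d_0$. We get
\[
L(s,\Pi,\As\otimes\tau)\doteq\mathbf q^{1/2-s}
L(1-s,\tilde\Pi,\As\otimes\tilde\tau).
\]
Since $\Pi$ and $\tau$ are unitary, this is the required functional
equation.
\end{proof}

\begin{Cor}\label{C:product}
Let $\pi$ be a Maass representation of $\GL_r(\A)$. Let $\Xi$ be a
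finite group of even characters, and let $\nu,\nu'$ be even characters
with $(\nu'/\nu)^2\in\Xi$. Then
\[
\prod_{\xi\in\Xi}L(s,\pi,Sym^2\otimes\tau\xi\nu)\,
L(s,\pi,\wedge^2\otimes\tau\xi\nu')
\]
is nice.
\end{Cor}
\begin{proof}
Let $M/F$ be the totally real abelian extension attached to $\Xi$. The
character $\eta=(\nu'/\nu)\circ\Nm_{M/F}$ is even and $\eta^2=1$. So it
defines a totally real quadratic \'etale algebra $L$ over $M$. Let
$\pi_M$ and $\pi_L$ be the base changes of $\pi$ (\cite{AC}). At every
place,
\[
\As(\pi_L)=Sym^2\rec(\pi_M)\oplus\big(\wedge^2\rec(\pi_M)\otimes\eta\big).
\]
By inductivity of $L$-factors and conductors, our product is the
function
\[
L\big(s,\pi_L,\As\otimes(\tau\nu)_M\big)
\]
over $M$.

Suppose that $L$ is a field. It is abelian over $F$, so $\pi_L$ is an
isobaric sum of conjugate Maass representations $\Pi_i$, which have
equal rank. We have
\[
\As(\pi_L)=\bigoplus_i\As(\Pi_i)\oplus\bigoplus_{i<j}
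\Ind_L^M\big(\rec(\Pi_i)\otimes\rec(\Pi_j')\big),
\]
where $\Pi_j'$ is the conjugate of $\Pi_j$ over $M$. Theorem
\ref{T:Asai} for $L/M$ applies to the first summands, and the same
theorem for $(L\times L)/L$ applies to the others. If $L$ is split,
apply it to each pair of cuspidal constituents of $\pi_M$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf Twists without zeros near $\Re(s)=1$}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Fix a Maass representation $\pi$ of $\GL_r(\A)$ with $r\geq2$. Let $S$
consist of the real places, the places above $2$, and the places where
$\pi$ or $\tau$ ramifies. Constants may depend on $F$, $\pi$ and
$\tau$. For an even character $\nu$ put
\begin{gather*}
\LS(s,\nu)=L^S(s,\pi,Sym^2\otimes\tau\nu),\qquad
\LE(s,\nu)=L^S(s,\pi,\wedge^2\otimes\tau\nu),\\
\LT(s,\nu)=\LS(s,\nu)\LE(s,\nu).
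\end{gather*}
For $\Xi,\nu,\nu'$ as in Corollary \ref{C:product} put
\[
\LP_\Xi(s;\nu,\nu')=\prod_{\xi\in\Xi}\LS(s,\xi\nu)\LE(s,\xi\nu').
\]
By that corollary $\LP_\Xi$ and $\LT$ are entire, with at most
exponential growth in vertical strips.

The exponents of a generic unitary representation lie in
$(-\frac12,\frac12)$, and $\tau$ is tempered. So at every finite place,
including those in $S$, the inverse roots of the local factors have
absolute value less than the residue cardinality. The gamma factors are
holomorphic for $\Re(s)\geq1$.

\begin{Lem}\label{L:growth}
There is a constant $C$, independent of $\Xi$, $\nu$ and $\nu'$, with
the following property. If the conductors of all $\xi\nu$ and $\xi\nu'$
have norm at most $Q$, then for $\Re(s)\geq-2$
\[
\log|\LP_\Xi(s;\nu,\nu')|\leq C\,|\Xi|\log\big(Q(|\Im s|+2)\big).
\]
\end{Lem}
\begin{proof}
For $\Re(s)\geq3$ the Euler product gives $\log\LP_\Xi\ll|\Xi|$. On
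$\Re(s)=-2$ we use the functional equation, whose constant has absolute
value $1$. The conductor is at most $(C_1Q^{2r^2})^{|\Xi|}$. For each
$\xi$ the quotient of the local factors at $1-s$ and $s$ is bounded at
the finite places of $S$. At the real places it does not depend on
$\xi$, $\nu$ or $\nu'$, and it grows polynomially. Now apply the
Phragm\'en--Lindel\"of principle to
$\LP_\Xi(s)(s+4)^{-C_2|\Xi|}$, with $C_2$ a large integer.
\end{proof}

Define $a(\n)$, $m(\n)$ and $b(\n)$, for ideals $\n$ prime to $S$, as
the Dirichlet coefficients of
\[
\LT(s,1),\qquad\LT(s,1)^{-1},\qquad L^S(s,\pi\times\tilde\pi)^4.
\]
Let $\alpha$ be the Satake parameter of $\pi_v$. By the two Cauchy
identities, the coefficients of $x^n$ in
$\prod_{i,j}(1-\alpha_i\alpha_jx)^{\mp1}$ are
\[
\sum_{|\ell|=n}s_\ell(\alpha)^2\quad\text{and}\quad
(-1)^n\sum_{|\ell|=n}s_\ell(\alpha)s_{\ell'}(\alpha).
\]
Here $s_\ell$ is the Schur function of a partition $\ell$, and $\ell'$
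is the conjugate partition. Both sums are bounded by
$\sum|s_\ell(\alpha)|^2$, which is the corresponding coefficient of
$L(s,\pi_v\times\tilde\pi_v)$. Since $\rec(\tau_v)$ is a sum of two
unitary characters, the Dirichlet convolution of $|a|$ and $|m|$
satisfies
\begin{equation}\label{E:majorant}
|a|*|m|\leq b.
\end{equation}
The series $\sum b(\n)\Nm\n^{-s}$ converges for $\Re(s)>1$
(\cite{JS}). So $\LT(s,\nu)$ converges absolutely and has no zero in
that region.

Let $0<\epsilon<\frac12$, and let the conductor of $\nu$ have norm at
most $Q$. On the line $\Re(s)=-\epsilon$ the functional equations give
\begin{align}
\LT(s,\nu)&\ll_\epsilon Q^{r^2(1+2\epsilon)}(|\Im s|+2)^{O(1)},\label{E:convex1}\\
L^S(s,\pi\times\tilde\pi\nu)^4&\ll_\epsilon
Q^{2r^2(1+2\epsilon)}(|\Im s|+2)^{O(1)}.\label{E:convex2}
\end{align}
If $\nu$ ramifies at a place outside $S$, the function in
(\ref{E:convex2}) is entire (\cite{MW}), with polynomial growth in
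vertical strips.

Consider the prime ideals $\q\notin S$ which have a totally positive
generator $\varpi\equiv1\bmod4$. For each of them fix one such
$\varpi$. The character of $F(\sqrt\varpi)/F$ is even and has conductor
$\q$. Let $\mathcal F(Q)$ be the set of these characters with
$\Nm\q\leq Q$. By the prime ideal theorem for ray classes,
$|\mathcal F(Q)|\gg Q/\log Q$ for large $Q$.

\begin{Prop}\label{P:density}
Fix $\sigma_0$ with $1-\frac1{12r^2}<\sigma_0<1$. There are $c,C>0$
with the following property. Let $\xi$ be an even character unramified
outside $S$, with conductor $\mathfrak f$. Let $t_0\in\R$,
$U=\Nm\mathfrak f\cdot(|t_0|+2)$ and $Q\geq U^C$. Then, for all but at
most $Q^{1-c}$ characters $\eta\in\mathcal F(Q)$, the function
$\LT(s,\xi\eta)$ has no zero with $\Re(s)\geq\sigma_0$ and
$|\Im s-t_0|\leq5$.
\end{Prop}
\begin{proof}
Suppose that $R$ characters $\eta$ have such a zero $\rho_\eta$. We
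know that $\Re\rho_\eta\leq1$. Put
\[
x_1=Q^{4r^2+1},\qquad x_2=Q^{6r^2},\qquad V(x)=e^{-x^2},
\]
and let $M(s)=\sum_{\Nm\n\leq x_1}m(\n)\xi\eta(\n)\Nm\n^{-s}$. Then
\[
\LT(s,\xi\eta)M(s)=1+\sum_{\Nm\n>x_1}e(\n)\xi\eta(\n)\Nm\n^{-s},
\]
where $e(\n)$ is independent of $\eta$ and $|e|\leq b$ by
(\ref{E:majorant}).

We smooth with $V$ and shift the contour. The zero $\rho=\rho_\eta$
cancels the only pole that is crossed, so
\begin{multline*}
V(1/x_2)+\sum_{\Nm\n>x_1}e(\n)\xi\eta(\n)\Nm\n^{-\rho}V(\Nm\n/x_2)\\
=\frac1{4\pi i}\int_{\Re z=-\epsilon}\LT(z,\xi\eta)M(z)
\Gamma\Big(\frac{z-\rho}2\Big)x_2^{z-\rho}\,dz.
\end{multline*}
By (\ref{E:convex1}) the right side is
$\ll U^{O(1)}Q^{5r^2+1-6r^2\sigma_0+O(\epsilon)}$. As $r\geq2$, this is
$\ll U^{O(1)}Q^{-2}$ for small $\epsilon$. So if $C$ is large, the sum
on the left has absolute value at least $\frac12$.

Multiply these sums by suitable numbers $z_\eta$ of absolute value $1$,
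add them, and apply the Cauchy--Schwarz inequality. For $x>x_1$ we have
\[
V(x/x_2)\leq 2V_1(x),\qquad V_1(x):=V(x/x_2)-V(x/x_1),
\]
and $V_1\geq0$ everywhere. Hence
\[
R^2\ll\Big(\sum_\n b(\n)\Nm\n^{1-2\sigma_0}V(\Nm\n/x_2)\Big)
\sum_{\eta,\eta'}\Big|\sum_\n b(\n)\eta(\n)\eta'(\n)\Nm\n^{-s'}V_1(\Nm\n)\Big|,
\]
where $s'=1+\rho_\eta+\bar\rho_{\eta'}-2\sigma_0$. Note that
$1\leq\Re s'<\frac54$ and $|\Im s'|\leq10$.

The first factor is $\ll x_2^{2-2\sigma_0+\epsilon}$. Each term with
$\eta=\eta'$ is $\ll x_2^\epsilon$. For $\eta\neq\eta'$ the inner sum
equals
\[
\frac1{4\pi i}\int L^S(s'+z,\pi\times\tilde\pi\eta\eta')^4\,
\Gamma(z/2)\,(x_2^z-x_1^z)\,dz.
\]
The integrand is holomorphic for $\Re z>-2$. Move the contour to
$\Re(s'+z)=-\epsilon$ and use (\ref{E:convex2}), with conductor at most
$Q^2$. The inner sum is then
$\ll Q^{4r^2+O(\epsilon)}x_1^{-1}=Q^{-1+O(\epsilon)}$.

Since $R\ll Q$, we conclude that
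\[
R^2\ll Q^{12r^2(1-\sigma_0)+O(\epsilon)}(R+R^2Q^{-1})
\ll Q^{12r^2(1-\sigma_0)+O(\epsilon)}R.
\]
This proves the proposition, because $12r^2(1-\sigma_0)<1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\bf The poles of $L(s,\pi,Sym^2\otimes\tau)$}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{Thm}\label{T:main}
Let $\pi$ be a Maass representation of $\GL_r(\A)$, $r\geq2$, and let
$\tau$ satisfy {\rm(H)}.
\begin{enumerate}
\item For every even $\eta$ with $\eta^2=1$, the product
\[
L(s,\pi,Sym^2\otimes\tau)\,L(s,\pi,\wedge^2\otimes\tau\eta)
\]
is nice.
\item The function $L(s,\pi,Sym^2\otimes\tau)$ continues
holomorphically to $\Re(s)>1-\frac1{12r^2}$, and has no zero with
$\Re(s)>1$.
\end{enumerate}
\end{Thm}
\begin{proof}
Part (1) is Corollary \ref{C:product} with $\Xi=\{1\}$, $\nu=1$ and
$\nu'=\eta$.

For part (2), fix $\sigma_0$ as in Proposition \ref{P:density}, and fix
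$t_0\in\R$. Let $\mathbb D$ be the open disc with center $4+it_0$ and
radius $4-\sigma_0$. It is enough to continue the function to each such
disc. Indeed these discs cover the half-plane, and two of them which
meet have a convex intersection that meets the line $\Re(s)=4$.
Constants may now depend on $\mathbb D$.

\medskip
\noindent\textbf{Step 1: the tower.}
For $n\geq0$ let $\Xi_n$ be the cyclic group of order $2^n$ of
characters attached to the $n$-th layer of the cyclotomic
$\Z_2$-extension of $F$. For a constant $n_0\geq2$, it consists of the
composites of $\Nm_{F/\Q}$ with the even Dirichlet characters modulo
$2^{n+n_0}$. So its elements are even and unramified outside $S$, and
their conductors have norm $2^{O(n+1)}$.

Apply Proposition \ref{P:density} to all $\xi\in\Xi_n$, with
$Q_n=2^{C'(n+1)}$ and $C'$ large. The number of excluded characters is
at most $2^nQ_n^{1-c}$, which is less than $|\mathcal F(Q_n)|$. So we
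can choose $\eta_n\in\mathcal F(Q_n)$ such that
\begin{equation}\label{E:good}
\LT(s,\xi\eta_n)\neq0\qquad(s\in\mathbb D,\ \xi\in\Xi_n).
\end{equation}

For $\Re(s)>2$ define logarithms by the Euler products, and put
\[
\ell_n(s)=2^{-n}\sum_{\xi\in\Xi_n}\log\LE(s,\xi\eta_n).
\]
By orthogonality, this Dirichlet series involves only the prime powers
$\mathfrak p^j$ with $\Nm\mathfrak p^j\equiv\pm1\bmod2^{n+n_0}$. Its
coefficients are $\ll\Nm\mathfrak p^j$. Hence
\begin{equation}\label{E:small}
\ell_n(s)\ll\sum_{\Nm\n\geq2^n}\Nm\n^{-2}\ll2^{-n}\qquad(\Re s\geq3).
\end{equation}

\medskip
\noindent\textbf{Step 2: continuation of the differences.}
Let $\xi_{n+1}$ generate $\Xi_{n+1}$, and write $\LP_n=\LP_{\Xi_n}$.
Let $\nu'$ be one of the characters $\eta_n$, $\eta_{n+1}$ and
$\xi_{n+1}\eta_{n+1}$. Then $(\nu'/\eta_n)^2\in\Xi_n$, so
$\LP_n(s;\eta_n,\nu')$ and $\LP_n(s;\nu',\eta_n)$ are entire. Their
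product is
\[
\prod_{\xi\in\Xi_n}\LT(s,\xi\eta_n)\LT(s,\xi\nu'),
\]
which has no zero in $\mathbb D$ by (\ref{E:good}) for $n$ and
$n+1$. Therefore $\log\LP_n(s;\eta_n,\nu')$ continues holomorphically
to $\mathbb D$.

By Lemma \ref{L:growth} the real part of this logarithm is at most
$O(2^n(n+1))$ on $\mathbb D$. Its value at the center is $O(2^n)$. By
the Borel--Carath\'eodory inequality it is $O(2^n(n+1))$ on each
compact subset of $\mathbb D$.

In the following combination the symmetric square factors cancel:
\begin{multline*}
2^{n+1}(\ell_{n+1}-\ell_n)=\log\LP_n(s;\eta_n,\eta_{n+1})\\
+\log\LP_n(s;\eta_n,\xi_{n+1}\eta_{n+1})-2\log\LP_n(s;\eta_n,\eta_n).
\end{multline*}
So $\ell_{n+1}-\ell_n$ continues holomorphically to $\mathbb D$, and it
is $O(n+1)$ on each compact subset.

\medskip
\noindent\textbf{Step 3: summation.}
Let $1<\rho_1<\rho_2<4-\sigma_0$, and consider the circles about
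$4+it_0$ of radii $1$, $\rho_1$ and $\rho_2$. On the first,
$\ell_{n+1}-\ell_n\ll2^{-n}$ by (\ref{E:small}). On the third,
$\ell_{n+1}-\ell_n\ll n+1$ by Step 2. Hadamard's three circles theorem
gives, on and inside the second,
\[
\ell_{n+1}-\ell_n\ll(n+1)2^{-\delta n},\qquad
\delta=\frac{\log(\rho_2/\rho_1)}{\log\rho_2}>0.
\]
Hence $-\sum_{n\geq0}(\ell_{n+1}-\ell_n)$ converges locally uniformly
on $\mathbb D$. By (\ref{E:small}) its sum is
$\ell_0=\log\LE(s,\eta_0)$ near the center. Thus $\LE(s,\eta_0)$
continues to a holomorphic function without zeros on $\mathbb D$.

The reciprocals of the local factors at $S$ are entire. So
$L(s,\pi,\wedge^2\otimes\tau\eta_0)^{-1}$ is holomorphic on
$\mathbb D$. Part (1) now shows that $L(s,\pi,Sym^2\otimes\tau)$ is
holomorphic on $\mathbb D$.

\medskip
\noindent\textbf{Step 4: non-vanishing.}
By (\ref{E:good}), the function
$\LS(s,\eta_0)=\LT(s,\eta_0)/\LE(s,\eta_0)$ is holomorphic and has no
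zero on $\mathbb D$. So $\LE(s,1)=\LP_0(s;\eta_0,1)/\LS(s,\eta_0)$ is
holomorphic there. The product $\LS(s,1)\LE(s,1)=\LT(s,1)$ has no zero
with $\Re(s)>1$, so neither has $\LS(s,1)$. Local factors never vanish,
and the proof is complete.
\end{proof}

\begin{Rmk}
The number $\frac1{12r^2}$ enters only through (\ref{E:good}). Suppose
that $\LT(s,\xi)$ has no zero with $\Re(s)>\frac12$ for all
$\xi\in\bigcup_n\Xi_n$, as the Riemann hypothesis and the Ramanujan
conjecture predict. Then one may take every $\eta_n=1$, and the same
proof gives holomorphy for $\Re(s)>\frac12$.
\end{Rmk}

At a real place $Sym^2\rec(\pi_v)$ is a sum of characters, while
$\rec(\tau_v)$ is irreducible. So $\tilde\tau$ cannot be a constituent
of the conjectural lift $Sym^2\pi$, and functoriality predicts the
following statement, which we leave open.

\begin{Con}\label{Con:main}
For $\pi$ and $\tau$ as in Theorem \ref{T:main}, the function
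$L(s,\pi,Sym^2\otimes\tau)$ is entire.
\end{Con}

\end{document}
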